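\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{bm}
\numberwithin{equation}{section}

\newtheorem{propn}{Proposition}[section]
\newtheorem{thm}[propn]{Theorem}
\newtheorem{lemma}[propn]{Lemma}
\newtheorem{cor}[propn]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[propn]{Definition}
\newtheorem{rem}[propn]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cla}{\mathcal{A}}
\newcommand{\clb}{\mathcal{B}}
\newcommand{\clc}{\mathcal{C}}
\newcommand{\clf}{\mathcal{F}}
\newcommand{\clh}{\mathcal{H}}
\newcommand{\clk}{\mathcal{K}}
\newcommand{\clq}{\mathcal{Q}}
\newcommand{\clr}{\mathcal{R}}
\newcommand{\z}{\bm{z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
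\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Undecidability of isometric dilation]{Isometric dilations and von Neumann inequality for commuting matrices are undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Ando's theorem, every commuting pair of contractions has an isometric dilation. A long line of work seeks to single out the commuting triples that have one. We prove that no algorithm can do so, even for nilpotent matrices of one fixed size with rational entries. For tuples of a larger fixed length, the validity of the von Neumann inequality is also undecidable. Moreover, the set of dilatable triples of large matrices is not semialgebraic, and is not definable in any o-minimal structure. The same holds for the set of solvable data of the matrix Carath\'eodory--Fej\'er problem on the tridisc. The proofs rest on a construction that converts linear matrix inequalities for bounded analytic functions on the disc into dilation problems for triples.
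\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

This paper is concerned with recognizing the commuting tuples of contractions that have an isometric dilation, and those that satisfy the von Neumann inequality. We write $\T^n(\clh)$ for the set of commuting $n$-tuples of contractions on a Hilbert space $\clh$, and $T^{\alpha}=T_1^{\alpha_1}\cdots T_n^{\alpha_n}$. A commuting tuple $V$ of isometries on $\clk\supseteq\clh$ is an \textit{isometric dilation} of $T\in\T^n(\clh)$ if
\[
T^{\alpha}=P_{\clh}V^{\alpha}|_{\clh}\qquad(\alpha\in\Z_+^n).
\]
In this case we say that $T$ \textit{dilates}. Commuting isometries extend to commuting unitaries \cite{NF}, so $V$ may be taken to consist of unitaries. Hence a tuple that dilates satisfies the \textit{von Neumann inequality}
\begin{equation}\label{eq-vN}
\|p(T)\|\le\sup_{\z\in\D^n}|p(\z)|\qquad(p\in\C[z_1,\dots,z_n]).
\end{equation}
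Every tuple dilates when $n=1$ or $n=2$, by the theorems of Sz.-Nagy and Ando \cite{An}. For $n=3$, Parrott \cite{Par} found matrices that do not dilate, and Varopoulos \cite{V} and Crabb and Davie \cite{CD1} found matrices that violate \eqref{eq-vN}.

One is thus led to ask for a description of the tuples that do dilate. This question is the starting point of Barik, Das and Sarkar \cite{BDS}, and the known answers are of two kinds.

The first kind consists of conditions that can be checked but cover only special tuples. These include Brehmer's positivity condition (see \cite{NF}) and the conditions of Grinshpan, Kaliuzhnyi-Verbovetskyi, Vinnikov and Woerdeman \cite{VV}. They also include the classes in \cite{BDHS, BD}, and the class $\mathcal{P}_n(\clh)$ of \cite{BDS}, which is modelled on the commutant lifting theorem of Ball, Li, Timotin and Trent \cite{BLTT}. For very small matrices see \cite{CD, Dr, K1}, and for recent estimates related to \eqref{eq-vN} see \cite{Ha, HW}.

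The second kind consists of exact criteria that involve infinitely many conditions. The basic one is Arveson's theorem \cite{Ar} (see also \cite[Chapter 7]{Pau}): $T$ dilates if and only if \eqref{eq-vN} holds for all matrix-valued polynomials.

For a tuple of matrices one would hope for a criterion that is both exact and finite, as Pick's criterion is for interpolation in the disc. We show that there is none. The obstruction comes from a problem in one variable.

\begin{defn}\label{defn-pencil}
A \textit{pencil} of size $p$ is an expression
\[
G(z,h)=G'+zG''+h_1G_1+\dots+h_\ell G_\ell
\]
whose coefficients are $p\times p$ matrices. A \textit{solution} of $G$ is a tuple $h=(h_1,\dots,h_\ell)$ in $H^\infty(\D)$ such that
\[
\re G(z,h(z))\ge0\qquad\text{for almost every }z\in\TT.
\]
Here $\re X=(X+X^*)/2$.
\end{defn}

We also need some terminology. A subset of $\N$ is \textit{recursively enumerable} if some algorithm lists its elements. For some of these sets, membership cannot be decided by any algorithm. A subset of $\R^k$ is \textit{semialgebraic} if it is a finite Boolean combination of sets given by polynomial inequalities, and a map is semialgebraic if its graph is. An \textit{o-minimal structure} on the real field is a class of sets, called definable, with three properties: it contains the semialgebraic sets; it is closed under products, Boolean operations and projections; and its subsets of $\R$ are finite unions of points and intervals \cite{vdD}.

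\begin{defn}\label{defn-family}
An \textit{effective family} is a semialgebraic map $a\mapsto T(a)$ from $[0,\infty)$ into $\T^n(\C^d)$ such that, for $a\in\N$, the entries of $T(a)$ are rational numbers that can be computed from $a$.
\end{defn}

\textit{The main results of this paper are the following.} Let $\mathsf{S}\subseteq\N$ be any recursively enumerable set.

(i) There is an effective family of \textit{triples} of nilpotent matrices such that, for $a\in\N$, the triple $T(a)$ dilates if and only if $a\notin\mathsf{S}$ (Theorem \ref{thm-main}).

(ii) For some $n$ there is an effective family of $n$-tuples of nilpotent matrices such that, for $a\in\N$, the tuple $T(a)$ satisfies \eqref{eq-vN} if and only if $a\notin\mathsf{S}$ (Theorem \ref{thm-vN}).

Both properties are therefore undecidable for matrices of a fixed size. By Ando's theorem, the number three in (i) is optimal. It also follows that no finite system of polynomial inequalities, even with quantifiers over finitely many auxiliary matrices, characterizes dilation (Corollary \ref{cor-main}). The same is true of matrix Carath\'eodory--Fej\'er interpolation on $\D^3$, and hence of commutant lifting on $\D^3$ (Corollary \ref{cor-CF}).

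We use the following theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma}. For each recursively enumerable $\mathsf{S}$ there is a polynomial $P$ with integer coefficients such that
\begin{equation}\label{eq-DPRM}
\mathsf{S}=\{a\in\N: P(a,k)=0\text{ for some }k\in\Z^{\nu}\}.
\end{equation}
The passage from a Diophantine equation to a real inequality involving sines is due to Richardson \cite{Ri}. The use of norm equalities to pin down a dilation goes back to Parrott \cite{Par}, and the block form in Section \ref{sec-vN} is modelled on the operators of Varopoulos \cite{V}. Results in a similar spirit are known for simultaneous stabilization in control theory \cite{BG} and for positivity in tensor products of free algebras \cite{MSZ}. We do not use them.

Section \ref{sec-examples} illustrates the two mechanisms of the proof. In Section \ref{sec-prep} we encode \eqref{eq-DPRM} in pencils. In Section \ref{sec-dilation} we convert pencils into commuting triples and prove (i). Section \ref{sec-vN} deals with (ii) and with interpolation.

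\section{Examples}\label{sec-examples}

We shall often use the following observation. If $U$ is a unitary dilation of $T$ and $x\in\clh$, then
\begin{equation}\label{eq-force}
\|T^\alpha x\|=\|x\|\quad\Longrightarrow\quad U^\alpha x=T^\alpha x.
\end{equation}

Let $u,e_1,e_2,f_1,f_2,v$ be an orthonormal basis of $\C^6$, and let $|c_1|,|c_2|\le1$. Put
\[
T_1u=e_1,\quad T_2u=e_2,\quad T_2f_1=T_1f_2=v,\quad T_3f_j=c_je_j,
\]
and let the operators vanish on the remaining basis vectors. All products $T_iT_j$ are zero, so $T\in\T^3(\C^6)$. If $U$ is a unitary dilation, then \eqref{eq-force} gives $e_j=U_ju$, $f_1=U_2^*v$ and $f_2=U_1^*v$. Thus
\[
c_j=\langle U_3f_j,e_j\rangle=\langle U_3v,U_1U_2u\rangle\qquad(j=1,2).
\]
So a dilation can exist only if $c_1=c_2$. In this example of Parrott type, each of the two routes from $u$ to $v$ imposes a linear equation on a mixed moment of $U$. In Section \ref{sec-dilation} we use many routes to impose an arbitrary system of linear equations.

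Next, let $t\in\R$ and consider the inequalities
\[
\re h_1\ge0,\qquad \re(h_1-z)\ge0,\qquad
\begin{bmatrix}1&\bar z&h_2\\ z&1&h_1-t\\ \bar h_2&\bar h_1-t&1\end{bmatrix}\ge0
\]
on $\TT$. Their direct sum has the form $\re G\ge0$ for a pencil $G$. The last inequality says that $h_1=t+zh_2$ and $|h_2|\le1$ (see Lemma \ref{lem-product}). A solution therefore has
\[
t=\re h_1(0)\ge\frac1{2\pi}\int_0^{2\pi}\max(\cos\theta,0)\,d\theta=\frac1\pi.
\]
Conversely, the nonconstant coefficients in the cosine series of $\max(\cos\theta,0)$ have absolute sum $\frac12+\frac1\pi<1$, so this series gives a solution for every $t\ge1/\pi$. At $t=1/\pi$ the solution is unique and transcendental. Thus a pencil can force its unknowns to be specific transcendental functions. We now exploit this systematically.

\section{Preparatory Results}\label{sec-prep}

Let $m$ denote normalized Lebesgue measure on $\TT$, or on $\TT^n$. A \textit{term} is a linear combination, with coefficients in $\Q(i)$, of $1$, $z$, $\bar z$, finitely many unknowns $h_j\in H^\infty(\D)$, and their conjugates. A \textit{system} is a finite list of inequalities $X\ge0$, required to hold almost everywhere on $\TT$, where each $X$ is a formally Hermitian matrix of terms.

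By taking a direct sum, we can write every system as $\re G(z,h)\ge0$ for a pencil $G$ with coefficients over $\Q(i)$. If $y$ is a term and $r$ is a real term, then $|y|\le r$ may be part of a system, since it means $\left[\begin{smallmatrix}r&y\\ \bar y&r\end{smallmatrix}\right]\ge0$.

\begin{defn}
A function $u\in L^\infty(\TT)$ is \textit{determined} if there are a solvable system and a term that equals $u$ for every solution of that system.
\end{defn}

A determined function may be used as a term in a new system: one appends its own system, written in fresh unknowns. In particular, the determined functions form a vector space over $\Q(i)$ that is closed under conjugation.

By an \textit{auxiliary unknown} we mean a term $h+\overline{h'}$ with fresh unknowns $h$ and $h'$. It can take any Lipschitz function as its value, because Lipschitz functions have absolutely convergent Fourier series.

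\begin{lemma}\label{lem-product}
Let $b,u,y\in\C$ and $C>0$. Then
\[
\begin{bmatrix}1&\bar b&u\\ b&|b|^2&y\\ \bar u&\bar y&C\end{bmatrix}\ge0
\]
if and only if $y=bu$ and $|u|^2\le C$.
\end{lemma}

\begin{proof}
The quadratic form vanishes at $(\bar b,-1,0)$. If the matrix is positive, this vector lies in its kernel, which gives $y=bu$. When $y=bu$, the form at $(x_1,x_2,x_3)$ equals the form of $\left[\begin{smallmatrix}1&u\\ \bar u&C\end{smallmatrix}\right]$ at $(x_1+\bar bx_2,x_3)$.
\end{proof}

So, if $b$ and $|b|^2$ are determined, a relation $y=bu$ between terms may be included in a system. This also imposes a bound on $u$, and we always take the integer $C$ large enough for the intended solution. With $b=z$, $y=h-c$ and a fresh unknown $u\in H^\infty(\D)$, we can impose $h(0)=c$ for any $c\in\Q(i)$.

Let $\clr$ be the set of Lipschitz functions $b$ on $\TT$ such that both $b$ and $|b|^2$ are determined.

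\begin{lemma}\label{lem-ring}
$\clr$ is a ring containing $z$ and $\Q(i)$. If $b\in\clr$, then $\bar b\in\clr$ and $|b|\in\clr$.
\end{lemma}

\begin{proof}
The claims about $z$, constants and conjugates are clear. If $b\in\clr$ and $u$ is determined and Lipschitz, then $bu$ is determined by the relation $y=bu$ with an auxiliary unknown $y$. For $b_1,b_2\in\clr$, this shows that $b_1b_2$ is determined, and so are
\[
|b_1b_2|^2=\bar b_1(b_1|b_2|^2)\quad\text{and}\quad |b_1+b_2|^2=|b_1|^2+|b_2|^2+2\re(b_1\bar b_2).
\]
Hence $\clr$ is a ring. Finally, let $y$ be the real part of an auxiliary unknown. The inequalities $|b|\le y$ and $\left[\begin{smallmatrix}1&y\\ y&|b|^2\end{smallmatrix}\right]\ge0$ hold exactly when $y=|b|$, which is Lipschitz.
\end{proof}

Let $\clf$ be the ring of quotients $b/b'$, where $b,b'\in\clr$ and $b'\ne0$ almost everywhere. It is closed under conjugation and absolute value. It also contains the reciprocal of each of its elements that is nonzero almost everywhere. The next lemma adds harmonic conjugation to these operations.

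\begin{lemma}\label{lem-conj}
Let $w\in\clr$ be real and nonzero almost everywhere, and suppose that $\sigma=\sgn w$ has mean zero. Let
\[
L(z)=\int_{\TT}\frac{\eta+z}{\eta-z}\,\sigma(\eta)\,dm(\eta)\qquad(z\in\D),
\]
and write $L=\sigma+is$ on $\TT$. Then $|w|2^L\in\clr$ and $s\in\clf$. Moreover, at each point $\zeta=e^{i\theta}$ with $w(\zeta)\neq0$,
\begin{equation}\label{eq-derivative}
\frac{ds}{d\theta}=2\int_{\TT}\frac{\sigma(\zeta)-\sigma(\eta)}{|\zeta-\eta|^2}\,dm(\eta).
\end{equation}
\end{lemma}

\begin{proof}
We have $L(0)=0$ and $|\re L|\le1$. Let $Z$ be the zero set of $w$, and let $\zeta\in\TT\setminus Z$. Subtracting a constant from $\sigma$ does not change $L'$, so
\[
L'(z)=\int_{\TT}\frac{2\eta}{(\eta-z)^2}\big(\sigma(\eta)-\sigma(\zeta)\big)\,dm(\eta).
\]
The integrand vanishes on the component of $\TT\setminus Z$ containing $\zeta$. Hence $L$ extends analytically across that arc. Since $\eta\zeta/(\eta-\zeta)^2=-|\eta-\zeta|^{-2}$, we obtain \eqref{eq-derivative}, together with the bound $|L'(\zeta)|\le C/\dist(\zeta,Z)$.

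Let $\varphi(\xi)$ be either $2^\xi$ or $(2+\xi)^{-1}$. Both $\varphi$ and $\varphi'$ are bounded on the strip $|\re\xi|\le1$. Suppose that $b$ is Lipschitz and vanishes on $Z$. Then $b\,\varphi(L)$, extended by zero on $Z$, is continuous, and its derivative is essentially bounded on $\TT\setminus Z$. So $b\,\varphi(L)$ is Lipschitz.

Put $r=\frac54|w|+\frac34w=2^\sigma|w|$, which lies in $\clr$. Consider the system
\[
h(0)=1,\qquad y=|w|h,\qquad |y|\le r,
\]
where $y$ is an auxiliary unknown. By the previous paragraph it has a solution with $h=2^L$. For any solution, $h2^{-L}$ lies in the unit ball of $H^\infty(\D)$ and equals $1$ at the origin, so $h=2^L$. Thus $|w|2^L$ is determined. Its squared modulus is $r^2\in\clr$, so $|w|2^L\in\clr$.

Now put $b=4w+2|w|=2(2+\sigma)w$, and consider the system
\[
h(0)=\tfrac12,\qquad y=bh,\qquad |w-y|\le|w|.
\]
The last inequality says that $\re h\ge(2+\sigma)|h|^2$ on $\TT$. The function $h=(2+L)^{-1}$ gives a solution, with equality.

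For any solution, $h$ has positive real part in $\D$. So does $1/h$, and its boundary values satisfy $\re(1/h)\ge2+\sigma$. A positive harmonic function dominates the Poisson integral of its boundary values. Hence $\re(1/h)\ge2+\re L$ in $\D$, with equality at the origin. Therefore $1/h=2+L$.

Thus $w-y$ is determined and Lipschitz, and $|w-y|^2=w^2$. It follows that $w-y\in\clr$, so $y\in\clr$, and $L=b/y-2\in\clf$. Hence $s\in\clf$.
\end{proof}

By iterating this lemma, we can make a single point of the circle carry any finite number of independent integers. Set
\[
\lambda=\pi/\log2=4.53\ldots.
\]

\begin{lemma}\label{lem-lattice}
For each $\nu$ there are real functions $t_0,\dots,t_\nu$ on $\TT$ such that:

\textup{(a)} $\lambda t_i\in\clf$ and $\sin\pi t_i\in\clf$ for all $i$;

\textup{(b)} for every $k\in\Z^{\nu+1}$ and $\delta>0$ there is an arc on which $|t_i-k_i|<\delta$ for all $i$.
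\end{lemma}

\begin{proof}
Let $w_0=\im z$. Given $w_j$, let $\sigma_j$, $L_j$ and $s_j$ be as in Lemma \ref{lem-conj}, and put
\[
w_{j+1}=\im\big(|w_j|2^{L_j}\big)=2^{\sigma_j}|w_j|\sin(\pi s_j/\lambda).
\]
Then $w_{j+1}\in\clr$. We check that the lemma applies again.

By \eqref{eq-derivative}, $s_j$ is strictly monotone on each component of $\{w_j\ne0\}$. So $w_{j+1}\ne0$ almost everywhere. Suppose that $\sigma_j(-z)=-\sigma_j(z)$, as is the case for $j=0$. Then $s_j$ is odd in the same sense, and so is $\sigma_{j+1}=\sgn\sin(\pi s_j/\lambda)$. In particular $\sigma_{j+1}$ has mean zero.

Thus $s_j$ and $\sin(\pi s_j/\lambda)$ are defined and belong to $\clf$ for all $j$. We put $t_i=s_{2i}/\lambda$, which gives (a).

Call a component of $\{w_j\ne0\}$ a \textit{$j$-cell} if each of its endpoints is an isolated zero at which $w_j$ changes sign. The upper half circle is a $0$-cell. Near an endpoint $\zeta_0$ of a $j$-cell, \eqref{eq-derivative} gives $|ds_j/d\theta|\ge c/|\zeta-\zeta_0|$ for some $c>0$. Hence $s_j$ maps each $j$-cell homeomorphically onto $\R$. It follows that, for each integer $k$, the part of a $j$-cell on which $k<s_j/\lambda<k+1$ is a $(j+1)$-cell.

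For the same reason, this $(j+1)$-cell contains $(j+2)$-cells in every neighbourhood of the endpoint at which $s_j/\lambda=k$. So every $j$-cell contains a $(j+2)$-cell on which $|s_j/\lambda-k|<\delta$. Applying this for $j=0,2,\dots,2\nu$ proves (b).
\end{proof}

\begin{thm}\label{thm-pencil}
Let $\mathsf{S}\subseteq\N$ be recursively enumerable. There are pencils $G_a$, $a\ge0$, whose coefficients are rational functions of $a$ over $\Q(i)$, such that $\|G_a'\|\le\frac12$ and the following hold for $a\in\N$.

\textup{(a)} If $a\in\mathsf{S}$, then $G_a$ has no solution.

\textup{(b)} If $a\notin\mathsf{S}$, then $G_a$ has a solution $h$ with $\|G_a(z,h(z))\|\le\frac12$ almost everywhere.
\end{thm}

\begin{proof}
Let $P$ be as in \eqref{eq-DPRM}, and let $D\ge1$ bound its degree. For $t=(t_0,\dots,t_\nu)\in\R^{\nu+1}$, let
\[
H(a,t)=t_0^DP(a,t_1/t_0,\dots,t_\nu/t_0).
\]
This is an integer polynomial, homogeneous of degree $D$ in $t$. Let $k$ be a point of $\Z^{\nu+1}$ nearest to $t$, so that $|t_i-k_i|\le|\sin\pi t_i|$. By the mean value theorem there is an integer $C$ such that, for all $a\ge0$ and all $t$,
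\[
|H(a,t)-H(a,k)|^2\le K(a,t):=C(1+a)^{2D}(1+|\lambda t|^2)^D\sum_{i=0}^{\nu}\sin^2\pi t_i.
\]
Define
\[
Q_a(t)=H(a,\lambda t)^2+K(a,t)+(2\lambda t_0-9)^2-\tfrac12,
\]
and note that $0<2\lambda-9<\frac1{10}$.

Suppose that $a\in\N\setminus\mathsf{S}$. If $k_0\ne1$, then $|t_0-1|\ge\frac12$, so $|2\lambda t_0-9|>1$. If $k_0=1$, then $H(a,k)$ is a nonzero integer, so
\[
1\le2H(a,t)^2+2K(a,t)\le2H(a,\lambda t)^2+2K(a,t).
\]
In both cases $Q_a(t)\ge0$.

Suppose instead that $a\in\mathsf{S}$, and let $P(a,k_1,\dots,k_\nu)=0$. Then $Q_a<0$ at $(1,k_1,\dots,k_\nu)$, and hence near that point.

Now substitute the functions of Lemma \ref{lem-lattice} for $t$. By part (a) of that lemma, $Q_a$ becomes a polynomial in $a$ of degree at most $2D$ whose coefficients are real elements of $\clf$. Multiply by the squared modulus of a common denominator. This gives real functions $b_0,\dots,b_{2D}\in\clr$. By part (b) of the lemma, for $a\in\N$,
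\[
\sum_{r=0}^{2D}a^rb_r\ge0\ \text{ almost everywhere}\quad\Longleftrightarrow\quad a\notin\mathsf{S}.
\]

Take one system that determines all the $b_r$, and fix a solution $h^\circ$ of it. Append the inequality $(1+a)^{-2D}\sum_r a^rb_r\ge0$, with each $b_r$ replaced by the real part of its term. The resulting pencil has no solution if $a\in\mathsf{S}$, and it has the solution $h^\circ$ if $a\in\N\setminus\mathsf{S}$. Its coefficients are bounded for $a\ge0$. Multiplying it by a small positive rational constant gives the two norm bounds.
\end{proof}

\section{Dilations of nilpotent triples}\label{sec-dilation}

In this section we attach a commuting triple to each pencil. Call a construction \textit{rational} if it uses only arithmetic operations and tests for zero, applied to rational constants and to the real and imaginary parts of its input. The number of steps must be bounded in terms of the dimensions of the input. For example, Gaussian elimination finds the equations of an affine subspace, or the orthogonal projection onto a span, by a rational construction. Such a construction defines a semialgebraic map, and it computes outputs over $\Q(i)$ from inputs over $\Q(i)$.

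We pass through an intermediate problem.

\begin{defn}\label{defn-completion}
A \textit{completion problem} of size $(N,M)$ asks for a function
\[
\Gamma=[\Gamma_{ij}]_{i,j=1}^3,\qquad\Gamma_{ij}\in L^\infty(\TT,M_N),
\]
such that $\Gamma\ge0$, $\Gamma_{ii}=I$, and $\Gamma_{ij}\in zH^\infty(\D,M_N)$ for $i>j$. In addition, $\Gamma$ must satisfy $M$ given equations, called \textit{ties}, of each of the types $(i,j)=(2,1),(3,2),(3,1)$.

One tie, of type $(2,1)$ and denoted by $*$, reads
\[
\langle\Gamma_{21}(z)e_*,f_*\rangle=z^2,
\]
where $e_*,f_*\in\C^N$ are unit vectors. Every other tie $\tau$, of type $(i,j)$, reads
\[
\langle\Gamma_{ij}(z)e_\tau,f_\tau\rangle=c_\tau z,
\]
where $e_\tau,f_\tau\in\C^N$ are nonzero and $|c_\tau|\le\|e_\tau\|\|f_\tau\|$.
\end{defn}

\begin{thm}\label{thm-key}
To each completion problem one can attach, by a rational construction, a triple $T\in\T^3(\C^d)$ of nilpotent matrices, where $d=3N(4M+1)^2+1$, such that $T$ dilates if and only if the problem is solvable.
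\end{thm}

\begin{proof}
\textit{Step 1: three families of subspaces.} Order $\Z^2$ coordinatewise. For $1\le r\le M$, assign to the $r$-th tie $\tau$ of each type the site
\[
s_\tau=\begin{cases}(-r,\ r-M-1)&\text{for type }(2,1),\\ (r,\ M+1-r)&\text{for type }(3,2),\\ (M+r,\ -M-r)&\text{for type }(3,1).\end{cases}
\]
Sites of the same type are pairwise incomparable. The sites of the first two types lie in the square $\Lambda=[-M,M]^2$. Those of the third type are incomparable with every point of $\Lambda$. Put
\[
o_1=(-2M,-2M),\qquad o_2=(0,0),\qquad o_3=(2M,2M).
\]
Then $o_j\le s_\tau\le o_i$ whenever $\tau$ has type $(i,j)$.

For $c\in\Z^2$ we define subspaces $E_i(c)\subseteq\C^N$. Let $E_1(o_1)=E_3(o_3)=\C^N$, and let
\begin{align*}
E_1(c)&=\spn\{e_\tau:\tau\text{ of type }(2,1)\text{ or }(3,1),\ c\le s_\tau\}&&\text{if }c\ge o_1,\ c\ne o_1,\\
E_3(c)&=\spn\{f_\tau:\tau\text{ of type }(3,2)\text{ or }(3,1),\ s_\tau\le c\}&&\text{if }c\le o_3,\ c\ne o_3,\\
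E_2(c)&=\spn\{f_\tau:\tau\text{ of type }(2,1),\ s_\tau\le c\}&&\text{if }c\in[-M,-1]^2,\\
E_2(c)&=\spn\{e_\tau:\tau\text{ of type }(3,2),\ c\le s_\tau\}&&\text{if }c\in[1,M]^2.
\end{align*}
Let $E_2(c)=\C^N$ at the other points of $\Lambda$, and let $E_i(c)=\{0\}$ in all remaining cases. Denote by $P_i(c)$ the orthogonal projection onto $E_i(c)$.

These subspaces have three properties. First,
\begin{equation}\label{eq-semi}
P_i(c'')P_i(c')P_i(c)=P_i(c'')P_i(c)\qquad(c\le c'\le c'').
\end{equation}
Indeed, if $E_i(c)$ and $E_i(c'')$ are nonzero, then $E_i(c')$ contains one of them. For $i=1$ it contains $E_1(c'')$, and for $i=3$ it contains $E_3(c)$. For $i=2$ we have $c'\in\Lambda$. Then $E_2(c')$ contains $E_2(c)$ if $c'\in[-M,-1]^2$, contains $E_2(c'')$ if $c'\in[1,M]^2$, and equals $\C^N$ otherwise.

Second, if $\tau$ has type $(i,j)$, then
\begin{equation}\label{eq-site}
E_j(s_\tau)=\C e_\tau\quad\text{and}\quad E_i(s_\tau)=\C f_\tau.
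\end{equation}

Third, if $i>j$, $c\le c'$, and both $E_i(c)$ and $E_j(c')$ are nonzero, then
\begin{equation}\label{eq-order}
c=c'=s_\tau\quad\text{for a tie $\tau$ of type }(i,j).
\end{equation}
For $(i,j)=(2,1)$, we have $c\in\Lambda$ and $c\le c'\le s_\tau$ for some $\tau$ of type $(2,1)$ or $(3,1)$. The second type is excluded by incomparability. Thus $c\in[-M,-1]^2$, so $c$ dominates a site of type $(2,1)$, which must be $s_\tau$. The case $(3,2)$ is symmetric. For $(3,1)$, we have $s_\tau\le c\le c'\le s_{\tau'}$, where $\tau$ has type $(3,2)$ or $(3,1)$ and $\tau'$ has type $(2,1)$ or $(3,1)$. This forces $\tau=\tau'$.

\smallskip
\textit{Step 2: the triple.} Identify $\C^d$ with the orthogonal sum of a line $\C g$, where $\|g\|=1$, and one copy of $\C^N$ for each pair $(i,c)$ with $1\le i\le3$ and $o_1\le c\le o_3$. Write $[i,c,\xi]$ for the vector $\xi$ in the summand $(i,c)$. Let
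\[
\clh=\C g\oplus\bigoplus_{i,c}E_i(c)\subseteq\C^d.
\]
We define $T$ on $\clh$ and extend it by zero on $\clh^\perp$. The extension does not affect the existence of a dilation.

Let $\hat T=(T_1,T_2)$ be given by $T_1g=T_2g=0$ and
\begin{equation}\label{eq-That}
\hat T^{\beta}[i,c,\xi]=[i,c+\beta,P_i(c+\beta)\xi]\qquad(\xi\in E_i(c))
\end{equation}
for $\beta=(1,0)$ and $\beta=(0,1)$. By \eqref{eq-semi}, these are commuting nilpotent contractions, and \eqref{eq-That} holds for all $\beta\in\Z_+^2$.

For a tie $\tau$ of type $(i,j)$, put $\bm{e}_\tau=[j,s_\tau,e_\tau]$ and $\bm{f}_\tau=[i,s_\tau,f_\tau]$. These vectors and $g$ are pairwise orthogonal. Define
\[
T_3\bm{f}_\tau=\frac{\bar c_\tau}{\|e_\tau\|^2}\,\bm{e}_\tau\quad(\tau\ne*),\qquad T_3\bm{f}_*=g,\qquad T_3g=\bm{e}_*,
\]
and let $T_3$ vanish on the orthogonal complement of $g$ and the vectors $\bm{f}_\tau$. Then $T_3$ is a contraction and $T_3^3=0$.

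By \eqref{eq-site} and \eqref{eq-order}, $T_1$ and $T_2$ annihilate each $\bm{e}_\tau$, and their adjoints annihilate each $\bm{f}_\tau$. All four of these operators annihilate $g$. Therefore
\[
T_1T_3=T_3T_1=T_2T_3=T_3T_2=0,
\]
and $T\in\T^3(\C^d)$. The construction is clearly rational.

\smallskip
\textit{Step 3: a dilation gives a solution.} Let $U$ be a unitary dilation of $T$ on $\clk$, and let $\hat U=(U_1,U_2)$. Define isometries $W_i:\C^N\to\clk$ by
\[
W_i\xi=\hat U^{-o_i}[i,o_i,\xi].
\]
If $\tau$ has type $(i,j)$, then $\hat T^{s_\tau-o_j}[j,o_j,e_\tau]=\bm{e}_\tau$ and $\hat T^{o_i-s_\tau}\bm{f}_\tau=[i,o_i,f_\tau]$. So \eqref{eq-force} gives
\begin{equation}\label{eq-wires}
\bm{e}_\tau=\hat U^{s_\tau}W_je_\tau\quad\text{and}\quad\bm{f}_\tau=\hat U^{s_\tau}W_if_\tau.
\end{equation}

Let $\mathsf{E}$ be the spectral measure of $U_3$. Then $\mu=[W_i^*\mathsf{E}(\cdot)W_j]_{i,j}$ is a positive matrix measure on $\TT$. For $i\ge j$ and $k\ge0$,
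\[
\Big\langle\int z^k\,d\mu_{ij}\,\xi,\eta\Big\rangle=\big\langle T_3^k\hat T^{o_i-o_j}[j,o_j,\xi],[i,o_i,\eta]\big\rangle=\delta_{k0}\delta_{ij}\langle\xi,\eta\rangle.
\]
Hence $\mu_{ii}=I\,m$. By positivity, $\mu=\Gamma m$ for a bounded function $\Gamma\ge0$. The same identity shows that $\Gamma_{ij}\in zH^\infty$ for $i>j$.

Finally, by \eqref{eq-wires},
\[
\int z^k\langle\Gamma_{ij}e_\tau,f_\tau\rangle\,dm=\langle U_3^k\bm{e}_\tau,\bm{f}_\tau\rangle\qquad(k\in\Z).
\]
The right side vanishes for $k\ge0$. For $k=-l<0$ it equals $\langle\bm{e}_\tau,T_3^l\bm{f}_\tau\rangle$, which is $c_\tau\delta_{l1}$ if $\tau\ne*$ and $\delta_{l2}$ if $\tau=*$. So $\Gamma$ satisfies all the ties.

\smallskip
\textit{Step 4: a solution gives a dilation.} Let $\Gamma$ be a solution, and let $V_1,V_2,V_3$ be the block columns of $\Gamma^{1/2}$. Then $V_i^*V_j=\Gamma_{ij}$, and each $V_i(z)$ is an isometry. The tie $*$ is a case of equality in the Cauchy--Schwarz inequality, so $V_1(z)e_*=z^2V_2(z)f_*$.

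Define $J:\clh\to L^2(\TT^3,\C^{3N})$ by
\[
J[i,c,\xi]=(z_1,z_2)^cV_i(z_3)\xi,\qquad Jg=z_3J\bm{f}_*=\bar z_3J\bm{e}_*.
\]
We claim that
\begin{equation}\label{eq-moments}
\langle\z^\alpha Jx,Jy\rangle=\langle T^\alpha x,y\rangle\qquad(x,y\in\clh,\ \alpha\in\Z_+^3).
\end{equation}
This shows that $J$ is an isometry and that multiplication by the coordinates is a unitary dilation of $T$.

Write $\alpha=(\beta,k)$. First let $x=[j,c,\xi]$ and $y=[i,c',\eta]$. Both sides of \eqref{eq-moments} vanish unless $c'=c+\beta$, and then the left side is $\int z^k\langle\Gamma_{ij}\xi,\eta\rangle\,dm$. If $i=j$, both sides equal $\delta_{k0}\langle\xi,\eta\rangle$. If $i>j$, both sides vanish. If $i<j$, then by \eqref{eq-site} and \eqref{eq-order} we may assume that $\beta=0$, $x=\bm{f}_\tau$ and $y=\bm{e}_\tau$. Both sides then equal $\bar c_\tau\delta_{k1}$ if $\tau\ne*$, and $\delta_{k2}$ if $\tau=*$.

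Next let $x=[j,c,\xi]\ne0$ and $y=g$. Both sides vanish unless $c+\beta=s_*$. In that case \eqref{eq-order} leaves two possibilities. If $j=1$, both sides vanish, because $Jg=\bar z_3J\bm{e}_*$. Otherwise $\beta=0$ and $x$ is a multiple of $\bm{f}_*$, and for $x=\bm{f}_*$ both sides equal $\delta_{k1}$.

Now let $x=g$ and $y=[i,c',\eta]\ne0$. Both sides vanish unless $c'=s_*+\beta$. If $i\ge2$, the left side is $\int z^{k+1}\langle\Gamma_{i2}f_*,\eta\rangle\,dm=0$, and the right side vanishes too. If $i=1$, then $\beta=0$ and $y$ is a multiple of $\bm{e}_*$, and for $y=\bm{e}_*$ both sides equal $\delta_{k1}$.

Finally, for $x=y=g$ both sides equal $\delta_{\alpha0}$. This proves \eqref{eq-moments}.
\end{proof}

The diagonal blocks of $\Gamma$ are constant, so a completion problem does not directly contain an inequality of the form $\re G\ge0$. The next proof shows that three blocks suffice to produce one.

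\begin{thm}\label{thm-reduction}
Let $G$ be a pencil of size $p$ with $\|G'\|\le\frac12$. By a rational construction one can attach to $G$ a triple $T_G\in\T^3(\C^d)$ of nilpotent matrices, with $d$ depending only on $p$, such that $T_G$ dilates if and only if $G$ has a solution $h$ satisfying
\begin{equation}\label{eq-bounds}
\|G(z,h(z))\pm\tfrac12I\|\le1\quad\text{almost everywhere, for both signs.}
\end{equation}
\end{thm}

\begin{proof}
For square matrices $A,B,C$ of the same size, put
\[
\Theta(A,B,C)=\begin{bmatrix}I&A^*&C^*\\A&I&B^*\\C&B&I\end{bmatrix}.
\]
The kernel argument of Lemma \ref{lem-product} shows that
\begin{equation}\label{eq-copy}
\Theta(X,I,Z)\ge0\iff\Theta(I,X,Z)\ge0\iff Z=X\text{ and }\|X\|\le1.
\end{equation}
Also, $\Theta(X,X,-I-X)$ maps $(u,u,u)$ to $(0,(I+X+X^*)u,0)$. So its quadratic form at $(u+v_1,u,u+v_3)$ is
\[
\langle(I+X+X^*)u,u\rangle+\|v_1\|^2+\|v_3\|^2-2\re\langle(I+X)v_1,v_3\rangle.
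\]
Hence
\begin{equation}\label{eq-halfplane}
\Theta(X,X,-I-X)\ge0\iff\re(X+\tfrac12I)\ge0\text{ and }\|I+X\|\le1.
\end{equation}

Let $q=4p+1$, and consider the following affine subspaces of $M_q$:
\begin{align*}
\cla&=\{X\oplus X\oplus I\oplus I\oplus\omega:\ X=G(\omega,h)-\tfrac12I,\ \omega\in\C,\ h\in\C^\ell\},\\
\clb&=\{Y\oplus I\oplus Y\oplus I\oplus0:\ Y\in M_p\},\\
\clc&=\{(-W-Z)\oplus Z\oplus Z\oplus W\oplus0:\ W,Z\in M_p\}.
\end{align*}
Each of them contains a contraction, and $\clc$ contains $0$.

After tensoring with $I_q$, each is the solution set in $M_{q^2}$ of equations $\langle Fe,f\rangle=c$ with $e,f\ne0$. This is the familiar reflexivity of ampliations (cf.\ \cite{Az}), and we recall the argument. Let $(\eps_k)$ be the standard basis of $\C^q$. A matrix $F$ lies in $M_q\otimes I_q$ exactly when
\[
\langle F(\eps_i\otimes\eps_k),\eps_j\otimes\eps_l\rangle=\langle F(\eps_i\otimes(\eps_k+\eps_l)),\eps_j\otimes(\eps_k-\eps_l)\rangle=0
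\]
for all $i,j$ and all $k\ne l$. An equation $\tr(AR)=c$ with $R\neq0$ can be written as
\[
\Big\langle(A\otimes I_q)\sum_kR\eps_k\otimes\eps_k,\ \sum_k\eps_k\otimes\eps_k\Big\rangle=c.
\]
Every equation obtained in this way has $|c|\le\|e\|\|f\|$, because a contraction satisfies it. The equations for $\clc$ have $c=0$.

Let $N=q^2$. Use the equations of $\cla\otimes I_q$, $\clb\otimes I_q$ and $\clc\otimes I_q$ as ties of types $(2,1)$, $(3,2)$ and $(3,1)$, respectively. Let $e_*=f_*=\eps_q\otimes\eps_1$. By repeating ties other than $*$, we can make the number of ties of each type equal to a number $M$ depending only on $q$. Let $T_G$ be the triple given by Theorem \ref{thm-key}.

Suppose that $\Gamma$ solves this completion problem. Then
\begin{equation}\label{eq-gauge}
\Gamma_{21}=zA\otimes I_q,\qquad\Gamma_{32}=zB\otimes I_q,\qquad\Gamma_{31}=z^2C\otimes I_q,
\end{equation}
where $A$, $B$ and $C$ take values in $\cla$, $\clb$ and $\clc$. The function $A$ is bounded and analytic, and the tie $*$ says that its last entry is $\omega=z$. Using a linear right inverse of the map $h\mapsto\sum h_jG_j$ on its range, we find $h\in H^\infty(\D)^\ell$ with
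\[
X(z)=G(z,h(z))-\tfrac12I.
\]

Conjugation by $I\oplus zI\oplus z^2I$ shows that $\Gamma\ge0$ if and only if $\Theta(A,B,C)\ge0$. The latter matrix is the direct sum of
\[
\Theta(X,Y,-W-Z),\quad\Theta(X,I,Z),\quad\Theta(I,Y,Z),\quad\Theta(I,I,W),\quad\Theta(z,0,0).
\]
By \eqref{eq-copy}, we have $X=Y=Z$, $W=I$ and $\|X\|\le1$. Now \eqref{eq-halfplane} shows that $h$ is a solution of $G$ satisfying \eqref{eq-bounds}.

Conversely, given such an $h$, put $X=Y=Z=G(z,h)-\frac12I$, $W=I$ and $\omega=z$. The five summands above are then positive on $\TT$, so \eqref{eq-gauge} defines a solution of the completion problem.
\end{proof}

We can now prove the first main result.

\begin{thm}\label{thm-main}
For every recursively enumerable set $\mathsf{S}\subseteq\N$ there is an effective family of triples of nilpotent matrices such that
\[
\mathsf{S}=\{a\in\N:T(a)\text{ has no isometric dilation}\}.
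\]
\end{thm}

\begin{proof}
Let $G_a$ be as in Theorem \ref{thm-pencil}. By Theorem \ref{thm-reduction}, for $a\in\N$ the triple $T_{G_a}$ dilates exactly when $a\notin\mathsf{S}$. This triple depends semialgebraically on $a$. For $a\in\N$, its entries lie in $\Q(i)$ and can be computed.

To make the entries rational, replace each entry $x+iy$ by $\left[\begin{smallmatrix}x&-y\\ y&x\end{smallmatrix}\right]$. Up to unitary equivalence, this replaces a tuple $T$ by $T\oplus\overline{T}$, which dilates if and only if $T$ does.
\end{proof}

\begin{cor}\label{cor-main}
There is $d_0$ such that the following hold for all $n\ge3$ and $d\ge d_0$.

\textup{(a)} No algorithm decides whether a tuple in $\T^n(\C^d)$ with rational entries dilates. In fact, no algorithm lists exactly those that do.

\textup{(b)} The set of tuples in $\T^n(\C^d)$ that dilate is not definable in any o-minimal structure on the real field. In particular, it is not semialgebraic.
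\end{cor}

\begin{proof}
Appending zero operators, or zero direct summands, does not affect the existence of a dilation. So in each part it is enough to treat $n=3$ and one value of $d$.

For (a), choose $\mathsf{S}$ whose complement is not recursively enumerable. For (b), let $\mathsf{S}$ be the set of even numbers. Then $\{a\ge0:T(a)\text{ dilates}\}$ contains every odd natural number and no even one. So it is not a finite union of points and intervals.
\end{proof}

\begin{rem}
Theorem \ref{thm-main} describes exactly which sets can arise from an effective family. Indeed, by Arveson's theorem, the failure of dilation is always witnessed by a matrix polynomial over $\Q(i)$, and each candidate can be tested by Tarski's decision procedure.

For matrices of a given size, Brehmer's condition and membership in the class $\mathcal{P}_n$ of \cite{BDS} are semialgebraic conditions with rational coefficients. Part (a) of the corollary shows that even an infinite computable list of sufficient conditions of this kind must miss some rational triple that dilates.
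\end{rem}

\section{von Neumann inequality for tuples of matrices}\label{sec-vN}

We now pass from matrix-valued polynomials to scalar ones, at the cost of more variables. Let $\eps_1,\dots,\eps_d$ be the standard basis of $\C^d$. The triples $T$ of Theorem \ref{thm-key} have the following two properties.

\smallskip
(P1) For each $j$, the vectors $T^\alpha\eps_j$, $\alpha\in\Z_+^3$, are pairwise orthogonal. So are the vectors $T^{*\alpha}\eps_j$.

(P2) If $T$ dilates, there is a measurable $\Delta:\TT^3\to M_d$ with $\Delta\ge0$, $\Delta_{jj}=1$ for all $j$, and $\int\z^\alpha\Delta\,dm=T^\alpha$ for all $\alpha\in\Z_+^3$.

\smallskip
Property (P1) holds because the nonzero vectors in each list lie in different summands of $\C^d$.

For (P2), extend the map $J$ of Step 4 to $\C^d$ by $\tilde Jx=JP_{\clh}x\oplus(I-P_{\clh})x$, where the second component is a constant function. Then \eqref{eq-moments} holds for $\tilde J$. Since $P_{\clh}\eps_j$ lies in a single summand, $\tilde J\eps_j$ has norm one at almost every point. So we may take $\Delta_{ij}(\z)=\langle(\tilde J\eps_j)(\z),(\tilde J\eps_i)(\z)\rangle$.

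\begin{propn}\label{prop-scalar}
Let $T\in\T^3(\C^d)$ consist of nilpotent matrices and satisfy \textup{(P1)} and \textup{(P2)}. By a rational construction one can attach to $T$ a commuting $(4d+3)$-tuple $\tilde T$ of nilpotent contractive matrices, of size depending only on $d$, such that the following are equivalent:

\textup{(a)} $T$ dilates;

\textup{(b)} $\tilde T$ dilates;

\textup{(c)} $\tilde T$ satisfies the von Neumann inequality.
\end{propn}

\begin{proof}
Choose positive rationals $\delta,\delta'$ with $\delta^2+\delta'^2=1$ and $d\delta^2\le1$. Let $S=T\oplus0$ on $\C^{2d}$, and list the real unit vectors $(\delta\eps_j,\pm\delta'\eps_j)$ as $g_1,\dots,g_{2d}$. They form a basis of $\C^{2d}$. Put
\[
\gamma_{kl}(\alpha)=\langle S^\alpha g_l,g_k\rangle\qquad(\alpha\in\Z_+^3).
\]

Let $\clq\subseteq H^2(\D^3)$ be the space of polynomials of total degree less than $d$, and let $Z=(Z_1,Z_2,Z_3)$ be the compression of the shifts to $\clq$. We use the superscript $t$ for the transpose with respect to the standard and monomial bases. Define $R_l,R_l':\clq\to\C^{2d}$ by
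\[
R_lf=f(S)g_l,\qquad R_l'f=f(S^t)g_l.
\]
These are contractions by (P1). Since $S^\alpha=0$ for $|\alpha|\ge d$, we have $R_lZ_i=S_iR_l$ and $R_l'Z_i=S_i^tR_l'$.

On $\clq\oplus\C^{2d}\oplus\C^{2d}\oplus\clq$, let $\tilde T$ consist of the three operators $Z_i\oplus S_i\oplus S_i^t\oplus Z_i^t$, together with the contractions
\begin{align*}
X_l(f,\xi,\eta,f')&=(0,R_lf,0,R_l^t\eta),\\
Y_k(f,\xi,\eta,f')&=(0,0,R_k'f,(R_k')^t\xi),
\end{align*}
for $1\le k,l\le2d$. The intertwining relations show that the first three operators commute with every $X_l$ and $Y_k$. Also $X_lX_k=Y_lY_k=0$. Finally, $(R_k')^tR_l$ and $R_l^tR_k'$ both have the matrix $[\gamma_{kl}(\beta+\beta')]_{\beta',\beta}$, so $X_lY_k=Y_kX_l$.

(a) $\Rightarrow$ (b). Let $\rho_j,\rho_j'$, for $1\le j\le d$, be independent random signs on a probability space $\Omega$. On $\TT^3\times\Omega$ define
\[
\phi_j=\delta\sum_{i=1}^d\rho_i(\Delta^{1/2})_{ij},\qquad\psi_j=\sqrt{-1}\,\rho_j'\,\frac{\phi_j}{|\phi_j|}\,(1-|\phi_j|^2)^{1/2},
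\]
with the convention $0/|0|=1$. Here $|\phi_j|\le\delta\sqrt d\le1$. The functions $\phi_j\pm\psi_j$ are unimodular. List them as $w_1,\dots,w_{2d}$, in the same order as the vectors $g_l$.

The averages over $\Omega$ of $\phi_j\bar\phi_i$, $\psi_j\bar\phi_i$ and $\psi_j\bar\psi_i$ are the $(i,j)$ entries of $\delta^2\Delta$, $0$ and $\delta'^2I$, respectively. Hence
\begin{equation}\label{eq-w}
\int_{\TT^3\times\Omega}\z^\alpha w_l\bar w_k=\gamma_{kl}(\alpha)\qquad(\alpha\in\Z_+^3).
\end{equation}

Let $u,v$ be the coordinates on $\TT^2$. On $L^2(\TT^3\times\Omega\times\TT^2)$ consider the commuting unitaries of multiplication by $z_i$, $uw_l$ and $v\bar w_k$. Map the basis vectors $\z^\beta$, $g_l$, $g_k$ and $\z^{\beta'}$ of the four summands to
\[
\z^\beta,\qquad uw_l,\qquad v\bar w_k,\qquad uv\,\bar{\z}^{\beta'},
\]
respectively. We compare the inner products given by a monomial in these unitaries with those given by the same monomial in $\tilde T$.

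Within each of the four summands only the monomials $\z^\alpha$ contribute, and the two agree by \eqref{eq-w} and the definition of $Z$. Between different summands, counting degrees in $u$ and $v$ leaves the following cases, where $\z^\alpha$ is the part of the monomial in the first three variables:
\begin{itemize}
\item from the first summand to the second or third, both give $\gamma_{kl}(\alpha+\beta)$;
\item from the second or third summand to the fourth, both give $\gamma_{kl}(\alpha+\beta')$;
\item from the first summand to the fourth, both give $\gamma_{kl}(\alpha+\beta+\beta')$.
\end{itemize}
All other inner products vanish on both sides. Thus $\tilde T$ dilates.

(b) $\Rightarrow$ (c) is clear.

(c) $\Rightarrow$ (a). Denote the variables corresponding to $X_l$ and $Y_k$ by $x_l$ and $y_k$. The functional
\[
p\mapsto\langle p(\tilde T)(1,0,0,0),(0,0,0,1)\rangle
\]
has norm at most one. By the Hahn--Banach theorem it is represented by a complex measure $\mu$ on $\TT^{4d+3}$ with $\|\mu\|\le1$. In particular,
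\[
\int\z^\alpha x_ly_k\,d\mu=\gamma_{kl}(\alpha).
\]
Since $\gamma_{kk}(0)=1$, we have $x_ky_k\mu=|\mu|$ for every $k$. Consequently,
\[
\int\z^\alpha x_l\bar x_k\,d|\mu|=\langle S^\alpha g_l,g_k\rangle\qquad(\alpha\in\Z_+^3).
\]
So $g_l\mapsto x_l$ embeds $\C^{2d}$ isometrically in $L^2(|\mu|)$, and multiplication by $z_1,z_2,z_3$ is a unitary dilation of $S$. It is therefore also a dilation of $T$.
\end{proof}

\begin{thm}\label{thm-vN}
For every recursively enumerable set $\mathsf{S}\subseteq\N$ there are $n$ and an effective family of $n$-tuples of nilpotent matrices such that
\[
\mathsf{S}=\{a\in\N:T(a)\text{ violates the von Neumann inequality}\}.
\]
In particular, there are $n$ and $d$ for which no algorithm decides whether a tuple in $\T^n(\C^d)$ with rational entries satisfies the von Neumann inequality.
\end{thm}

\begin{proof}
Apply Proposition \ref{prop-scalar} to the triples $T_{G_a}$, and then make the entries rational as in the proof of Theorem \ref{thm-main}. This last step is harmless, since $T\oplus\overline T$ satisfies \eqref{eq-vN} if and only if $T$ does.
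\end{proof}

We close with a consequence for commutant lifting. Let $\mathrm{CF}(n,k,r)$ be the set of Taylor polynomials, of total degree less than $k$, of analytic functions $\Phi:\D^n\to M_r$ with $\|\Phi\|_\infty\le1$. Describing this compact convex set is the Carath\'eodory--Fej\'er problem. It is the commutant lifting problem for the co-invariant subspace of $H^2_{\C^r}(\D^n)$ formed by the polynomials of degree less than $k$.

For $n=2$, the theorem of \cite{BLTT} expresses membership by the existence of two positive matrices satisfying linear matrix equations and inequalities. Thus $\mathrm{CF}(2,k,r)$ is semialgebraic. No such description is possible in three variables.

\begin{cor}\label{cor-CF}
There is $d$ such that $\mathrm{CF}(3,d,d)$ is not definable in any o-minimal structure on the real field. There are also $n$ and $k$ for which the same is true of $\mathrm{CF}(n,k,1)$.
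\end{cor}

\begin{proof}
Let $T(a)\in\T^3(\C^d)$ be the family of Theorem \ref{thm-main} for the set of even numbers. Then $T(a)^\alpha=0$ for $|\alpha|\ge d$. By Smith's theorem \cite[Proposition 8.11]{Pau}, the completely bounded norm of a map from an operator space into $M_d$ is the norm of its $d$-th amplification. Together with Arveson's theorem, this shows that $T(a)$ dilates if and only if
\[
\Big\|\sum_{|\alpha|<d}\Phi_\alpha\otimes T(a)^\alpha\Big\|\le1\qquad\text{for all }\ \sum_{|\alpha|<d}\Phi_\alpha\z^\alpha\in\mathrm{CF}(3,d,d).
\]
If $\mathrm{CF}(3,d,d)$ were definable, then so would be $\{a\ge0:T(a)\text{ dilates}\}$. This is impossible, as in Corollary \ref{cor-main}. The second assertion follows in the same way from Theorem \ref{thm-vN}.
\end{proof}

The matrices in these constructions are very large, and we have made no attempt to reduce their size. Also, the number $n$ in Theorem \ref{thm-vN} is much larger than three. Whether the scalar von Neumann inequality is already undecidable for triples is not settled by our method.

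\end{document}
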